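\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{{\bf Theorem}}[section]
\newtheorem{lem}[thm]{{\bf Lemma}}
\newtheorem{cor}[thm]{{\bf Corollary}}
\newtheorem{prop}[thm]{{\bf Proposition}}
\newtheorem{ques}[thm]{Question}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}

\begin{document}

\title[The minimal normalized entropy on punctured surfaces]
{The minimal normalized entropy of pseudo-Anosovs on punctured surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the dilatation $\lambda$ of any pseudo-Anosov on a surface $\varSigma$ with at least one puncture satisfies
$$\lambda^{|\chi(\varSigma)|}\ge \tfrac{3+\sqrt5}{2}.$$
Equality holds only for the monodromies of the figure $8$ knot exterior and its sister. No assumption is made on the genus or on the singularities of the invariant foliations. This is the sharp form of Penner's lower bound for punctured surfaces, and it answers a question of Kin, Kojima and Takasawa. The inequality was known when all singularities lie at the punctures. Our proof bounds a weighted count of periodic orbits by means of the maximum principle, and plays this bound against the mod $2$ homology of the surface.
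\end{abstract}
\maketitle

\section{Introduction}

\subsection{Minimal dilatations and normalized entropies}

Let $\varSigma=\varSigma_{g,n}$ be an oriented surface of genus $g$ with $n$ punctures, and suppose that $\chi(\varSigma)<0$. Homeomorphisms preserve orientation unless we say otherwise, and they may permute the punctures. For a pseudo-Anosov $\Phi:\varSigma\to\varSigma$ with dilatation $\lambda(\Phi)$, the {\it normalized entropy} is
$$\Ent(\Phi)=|\chi(\varSigma)|\log\lambda(\Phi).$$
We write $\delta_{g,n}$ for the least dilatation on $\varSigma_{g,n}$, and $\mu=\frac{1+\sqrt5}{2}$ for the golden ratio. Thus $\mu^2=\frac{3+\sqrt5}{2}$.

Penner's inequality \cite{Penner}
$$\log\delta_{g,n}\ge\frac{\log 2}{12g-12+4n}$$
says that $\Ent$ is bounded below by a positive universal constant. One would like to know the best constant and the mapping tori which attain it. The corresponding problem for the volume of orientable cusped hyperbolic $3$-manifolds was solved by Cao and Meyerhoff \cite{CM}. The minimizers are the figure $8$ knot exterior $m004$ and its sister $m003$. Both are once-punctured torus bundles, with monodromies of trace $\pm3$ and normalized entropy $\log\mu^2$.

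Kin, Kojima and Takasawa computed the normalized entropies of all fibered $1$-cusped manifolds of volume at most $2.848$, and were led to the following.

\begin{ques}[{\cite[Section 4]{KKT}}]\label{ques}
Does the monodromy of every $1$-cusped hyperbolic fibered $3$-manifold with Betti number $1$ have normalized entropy at least $\log\mu^2$? Are $m003$ and $m004$ the only cases of equality?
\end{ques}

\subsection{Fully punctured pseudo-Anosovs}

A pseudo-Anosov is {\it fully punctured} if its invariant foliations have no singularities in the interior of the surface. Much is known for this class. Using McMullen's study of reciprocal Perron-Frobenius matrices \cite{McMullen}, Hironaka and Tsang proved that $\Ent\ge\log\mu^4$ when there are at least two orbits of punctures \cite{HT}. Tsang then listed all fully punctured pseudo-Anosovs with $\Ent\le\log\mu^4$ by a computer search through veering triangulations, and found that the minimum is $\log\mu^2$ \cite{Tsang}.

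Any pseudo-Anosov becomes fully punctured when its singularities are removed, but this can nearly triple $|\chi|$. For a general pseudo-Anosov on a punctured surface, the results above therefore give only
$$\lambda^{|\chi|}\ge\mu^{4/3}\approx 1.90 .$$
Interior singularities do occur in the smallest examples. The monodromy of $m011$ has five of them, and it has $\lambda^{|\chi|}\approx3.48$ \cite[Section 4]{KKT}. This is below the second smallest value $2+\sqrt3$ in Tsang's list. Sharp bounds which allow interior singularities are known on some surfaces of small complexity (see for instance \cite{HS,LT}), and in genus $0$ by work of Tsang and Zeng \cite{TZ}.

\subsection{Main results}

We remove the hypothesis on singularities in every genus.

\begin{thm}\label{thm_main}
Let $\Phi$ be a pseudo-Anosov on $\varSigma_{g,n}$ with $n\ge1$. Then
$$\Ent(\Phi)\ge\log\big(\tfrac{3+\sqrt5}{2}\big).$$
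Equality holds if and only if $(g,n)=(1,1)$ and $\Phi$ acts on homology with trace $\pm3$.
\end{thm}

This answers both parts of Question~\ref{ques} affirmatively. The restrictions on the number of cusps and on the Betti number are not needed, and non-orientable manifolds can be included.

\begin{cor}\label{cor_manifold}
Let $\Phi$ be the monodromy of a fibration, with connected fiber, of a cusped hyperbolic $3$-manifold $M$.
\begin{enumerate}
\item If $M$ is orientable, then $\Ent(\Phi)\ge\log\mu^2$. Equality holds exactly for $m003$ and $m004$.
\item If $M$ is non-orientable, then $\Ent(\Phi)\ge\log\mu$. Equality holds exactly for the Gieseking manifold.
\end{enumerate}
\end{cor}

For minimal dilatations we obtain the following.

\begin{cor}\label{cor_dil}\
\begin{enumerate}
\item For $n\ge1$ we have $\displaystyle\log\delta_{g,n}\ge\frac{2\log\mu}{2g-2+n}$.
\item If a pseudo-Anosov on a closed surface of genus $g\ge2$ has a periodic point of period $p$, then its dilatation satisfies $\lambda^{2g-2+p}>\mu^2$.
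\end{enumerate}
\end{cor}

In particular $\liminf_{g\to\infty}g\log\delta_{g,n}\ge\log\mu$ for each fixed $n\ge1$. For closed surfaces, $g\log\delta_{g,0}$ is conjectured to converge to $2\log\mu$ \cite{Hironaka,KKT}. We do not prove this conjecture, nor do we prove Theorem~\ref{thm_main} for $n=0$. See Section~\ref{section_remarks}.

\subsection{Idea of proofs}

Suppose that $\Phi$ has $\Ent(\Phi)\le\log\mu^2$ and has interior singularities. By the theorem of Hironaka and Tsang, there must be more than $|\chi(\varSigma)|$ of them. They use up most of the Euler characteristic, so the punctures of $\varSigma$ have few prongs. These prongs give a short periodic orbit in the transition graph of an invariant train track.

The characteristic polynomial of the transition matrix is an infinite product over periodic orbits. We remove some cyclotomic factors and study the integer $\theta_+(1)$, the value at $1$ of the remaining polynomial. There are three steps.
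\begin{enumerate}
\item The maximum principle bounds $\log|\theta_+(1)|$ from above, and every periodic orbit lowers the bound. The short orbit gives $|\theta_+(1)|<2$.
\item If $\theta_+(1)=0$, then the transition graph has at least four short cycles. We show that these force too much entropy.
\item If $\theta_+(1)=\pm1$, we compare with the action on homology mod $2$. There is then a single orbit of $3$-pronged singularities, and it is too small to account for the Euler characteristic.
\end{enumerate}

The train tracks come from \cite{HT} and the clique polynomial from \cite{McMullen}. Tsang and Zeng \cite{TZ} combined these two tools with short periodic orbits in their work on braids. The inequality in step (1) is modeled on the explicit formula method for discriminants \cite{Odlyzko}. Our proof uses no census of triangulations, so it also gives a new proof of Tsang's value for the fully punctured minimum.

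\subsection{Organization of the paper}

Section~\ref{section_track} attaches two polynomials to a pseudo-Anosov and proves the inequality used in step (1). Section~\ref{section_cycles} is about directed graphs, and contains step (2). The main results are proved in Section~\ref{section_proof}. Section~\ref{section_remarks} comments on closed surfaces.

\section{Train tracks and their polynomials}\label{section_track}

\subsection{Standardly embedded train tracks}

We need the following results of Hironaka and Tsang. Punctures at regular points of the foliations are allowed in the statement.

\begin{thm}[\cite{HT}]\label{thm_HT}
Let $\Phi$ be a fully punctured pseudo-Anosov with dilatation $\lambda$ on a surface of Euler characteristic $-N$. Suppose that there are at least two orbits of punctures.
\begin{enumerate}
\item We have $\lambda^N\ge\mu^4$, and the inequality is strict if $N\ge3$.
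\item For any partition of the punctures into nonempty invariant sets $X_I$ and $X_O$, there is an invariant train track $\tau$ for $\Phi$ which is a spine of the surface and has the following properties.
\begin{itemize}
\item Each $k$-pronged puncture in $X_I$ is encircled by a $k$-gon of {\em infinitesimal} edges. The polygons are disjoint, and their corners are the switches of $\tau$.
\item The other $N$ edges are called {\em real}. At each corner the infinitesimal half-edges lie on one side and the real half-edges on the other.
\item The train track map permutes the infinitesimal edges. It permutes the corners as $\Phi$ permutes the prongs at $X_I$.
\item The transition matrix $A$ on the real edges is Perron-Frobenius, with spectral radius $\lambda$.
\end{itemize}
\end{enumerate}
\end{thm}

In the rest of this section we assume that $X_O$ consists of $3$-pronged punctures. We number the orbits of punctures by $i$, and let $p_i$ be the size of the $i$th orbit.

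Let $\Gamma$ be the directed graph with adjacency matrix $A$. Its vertices are the real edges, and there is one arrow $e\to e'$ for each passage of the image of $e$ over $e'$. Orient the real edges, and give an arrow the sign $+1$ or $-1$ according to the direction of the passage. Let $B$ be the signed adjacency matrix. Then $B\equiv A\pmod 2$, and the spectral radius of $B$ is at most $\lambda$.

A {\it prime walk} is a closed directed walk, taken up to cyclic rotation, which is not a proper power. We denote its length by $|u|$ and the product of its signs by $\varepsilon(u)$. We have the usual identities of power series
\begin{equation}\label{eq_euler}
\begin{aligned}
\theta(t)&:=\det(I-tA)=\prod_u\big(1-t^{|u|}\big),\\
\zeta(t)&:=\det(I-tB)=\prod_u\big(1-\varepsilon(u)t^{|u|}\big),
\end{aligned}
\end{equation}
where $u$ runs over the prime walks.

By a {\it prong cycle} we mean an orbit of $\Phi$ on the set of prongs at $X_I$. Its length is its number of elements.

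\begin{lem}\label{lem_prong}
Each prong cycle determines a prime walk of the same length and of sign $+1$. Different prong cycles determine different prime walks.
\end{lem}

\begin{proof}
The real half-edges at a corner are ordered from left to right. Send each real half-edge to the first half-edge of its image. This map covers the permutation of the corners, and it weakly preserves the order because $\Phi(\tau)$ is embedded. A weakly order-preserving self-map of a finite linearly ordered set has a fixed point. Hence a corner of period $\ell$ has a half-edge of period $\ell$. Following this half-edge we get a closed walk of length $\ell$ and sign $+1$.

For primality and distinctness, it suffices to show that two different periodic half-edges cannot trace the same infinite walk. If they did, they would be the two ends of one edge, and the image of every edge along the walk would contain only one real edge. The walk would then have no exit. This is impossible, since $\Gamma$ is strongly connected and $\lambda>1$.
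\end{proof}

\subsection{Two factorizations}

A polynomial $F$ of degree $d$ is {\it reciprocal} if $t^dF(1/t)=\pm F(t)$, and {\it palindromic} if the sign is $+$. If a palindromic polynomial vanishes at $1$, it does so to even order.

Let $\overline\varSigma$ be the closed surface obtained by filling in all punctures. Let $\Delta(t)=\det(I-t\Phi_*)$, where $\Phi_*$ is the action on $H_1(\overline\varSigma)$.

\begin{lem}\label{lem_zeta}
We have $\displaystyle\zeta(t)=\frac{\Delta(t)}{(1-t)^2}\prod_i(1-t^{p_i})$. In particular $\zeta$ is reciprocal.
\end{lem}

\begin{proof}
Collapse each polygon of $\tau$ to its puncture. The resulting graph has vertex set $X_I$ and is a spine of $\overline\varSigma\setminus X_O$. So $B$ represents the action of $\Phi$ on $H_1(\overline\varSigma\setminus X_O,X_I)$. By the exact sequences in homology, removing $X_O$ multiplies $\Delta$ by $(1-t)^{-1}\prod(1-t^{p_i})$, where the product is over the orbits in $X_O$. Passing to homology relative to $X_I$ contributes the analogous factor for $X_I$.
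\end{proof}

The next lemma is a form of the decomposition into a symplectic polynomial and a puncture polynomial; compare \cite{BBK,HT}.

\begin{lem}\label{lem_theta}
There is a set $J$ of orbits in $X_I$ with the following properties.
\begin{enumerate}
\item The quotient $\theta_+(t)=\theta(t)/\prod_{i\in J}(1-t^{p_i})$ is a palindromic polynomial with integer coefficients.
\item The punctures of an orbit in $J$ have an even number of prongs, and these prongs form at least two prong cycles.
\end{enumerate}
\end{lem}

\begin{proof}
Consider the orientation double cover $\widetilde\tau$ of $\tau$, and the corresponding cover of the surface. Its holonomy around a $k$-pronged puncture is $(-1)^k$. It is connected because $X_O\neq\emptyset$. Lift $\Phi$ so that the orientation of $\widetilde\tau$ is preserved, and let $W$ be the part of $H_1(\widetilde\tau;\mathbb R)$ on which the deck involution acts by $-1$.

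We compute $W$ from the anti-invariant cellular chains of $\widetilde\tau$, whose homology vanishes in degree $0$. On $1$-chains the lift acts by the transition matrix of all edges of $\tau$. On $0$-chains it acts by the permutation of the corners. This permutation is conjugate to that of the infinitesimal edges, so their contributions cancel. Hence $\theta(t)$ equals $\det(I-t\Phi_*)$ on $W$.

The radical of the intersection form on $W$ has a basis consisting of differences $c-c'$. Here $c$ and $c'$ are the two lifts of the boundary curve around a puncture with an even number of prongs. On the quotient by the radical the action is symplectic. Therefore
$$\theta(t)=\theta_0(t)\prod_i(1-\epsilon_it^{p_i}),$$
where $\theta_0\in\mathbb Z[t]$ is palindromic and $i$ runs over the orbits with an even number of prongs. The sign $\epsilon_i$ is $+1$ if the first return map preserves $c$, and $-1$ if it exchanges $c$ and $c'$.

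Let $J=\{i\mid\epsilon_i=+1\}$. Then (1) holds. The corners of the lifted polygon $c$ are alternately sources and sinks for the orientation of $\widetilde\tau$. If $i\in J$, the first return map preserves the sources, which gives (2).
\end{proof}

\subsection{The value at $1$}

For $x>0$ we put
$$\kappa(x)=\sum_{j\ge1}\frac{1-\tanh jx}{j},\qquad \Psi(x)=\kappa(x)+\frac x2 .$$

\begin{lem}\label{lem_max}
Let $F$ be a real reciprocal polynomial of degree $d$ with $F(0)=1$. Suppose that all its roots satisfy $e^{-h}\le|t|\le e^{h}$, where $h>0$. Write $\log F(t)=-\sum_{j\ge1}b_jt^j/j$. Then
$$\log|F(1)|\le\frac{dh}{2}-\sum_{j\ge1}\frac{b_j}{j}\,(1-\tanh jh).$$
\end{lem}

\begin{proof}
The function $U(z)=\log|e^{dz/2}F(e^{-z})|$ is subharmonic, even, and $2\pi i$-periodic. Fix $r>h$. On the lines $z=\pm r+iy$ it coincides with the harmonic function
$$x+iy\longmapsto\frac{dr}{2}-\sum_{j\ge1}\frac{b_j}{j}\,e^{-jr}\,\frac{\cosh jx}{\cosh jr}\,\cos jy .$$
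Apply the maximum principle at $z=0$, and note that $e^{-jr}/\cosh jr=1-\tanh jr$. Since $|b_j|\le de^{jh}$, we may let $r$ decrease to $h$.
\end{proof}

A factor $1-t^\ell$ of $F$ contributes exactly $\kappa(\ell h)$ to the sum in Lemma~\ref{lem_max}. We will use the following estimates.

\begin{lem}\label{lem_kappa}\
\begin{enumerate}
\item $\Psi$ is decreasing on $(0,\log\mu^2]$. Moreover $\Psi(\log\mu^2)>0.758$ and $\Psi(\log\mu)>0.92$.
\item $2\kappa(2y)-\kappa(y)+y\ge0$ for all $y>0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We have $\Psi'(x)=\frac12-\sum_j\cosh^{-2}jx$. For $x\le\log\mu^2$ this is at most $\frac12-\frac49-\frac4{49}<0$. The values of $\tanh$ at $\log\mu$, $\log\mu^2$, $\log\mu^4$, $\log\mu^6$ are $\frac1{\sqrt5}$, $\frac{\sqrt5}3$, $\frac{3\sqrt5}7$, $\frac{4\sqrt5}9$. The first bound follows from three terms of the series, and the second from two terms.

(2) The terms of $\kappa(y)$ with even $j$ add up to $\kappa(2y)/2$. Each term with odd $j\ge3$ is smaller than the one before it. Hence $\kappa(y)\le1-\tanh y+\kappa(2y)$. Since $\kappa(2y)\ge1-\tanh2y$, the expression in (2) is at least $y+\tanh y-\tanh2y$, which is nonnegative.
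\end{proof}

\section{Short cycles in directed graphs}\label{section_cycles}

In this section $\Gamma$ is any strongly connected directed graph with $N$ vertices, adjacency matrix $A$ and spectral radius $\lambda>1$. We set
$$P=\lambda^N,\qquad K=\mu^6=17.944\ldots .$$
The {\it weight} of a prime walk $u$ is $w(u)=\lambda^{-|u|}$. A {\it cycle} is a prime walk which visits no vertex twice. Two cycles {\it meet} if they share a vertex, and are {\it disjoint} otherwise.

\subsection{Clique polynomials}

For a set $\cC$ of cycles, let
$$Q_\cC(t)=\sum(-1)^k\,t^{|u_1|+\dots+|u_k|},$$
where the sum is over all subsets $\{u_1,\dots,u_k\}$ of $\cC$, including the empty one, whose members are pairwise disjoint. If $\cC$ consists of all cycles, then $Q_\cC(t)=\det(I-tA)$. For any $\cC$, the polynomial $Q_\cC$ has no root in $[0,1/\lambda)$. This is because its least positive root is the inverse of a growth rate which increases with $\cC$; see \cite[Theorems 1.4 and 4.2]{McMullen}. Thus
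$$Q(\cC):=Q_\cC(1/\lambda)\ge0 .$$

For a cycle $u\notin\cC$, let $\cC^u$ be the set of members of $\cC$ disjoint from $u$. Then
\begin{equation}\label{eq_rec}
Q(\cC\cup\{u\})=Q(\cC)-w(u)\,Q(\cC^u).
\end{equation}
We record three consequences.
\begin{itemize}
\item $Q(\cC)$ does not increase when $\cC$ is enlarged. Hence $Q(\cC\cup\{u\})\le(1-w(u))\,Q(\cC)$.
\item $Q(\cC)>0$ unless $\cC$ contains every cycle. Indeed, suppose that $\cC$ is minimal with $Q(\cC)=0$ and omits a cycle. As $\Gamma$ is strongly connected, some $u\notin\cC$ meets a member of $\cC$. Then (\ref{eq_rec}) is negative, which is impossible.
\item If two cycles meet, their weights have sum at most $1$. A prime walk which is not a cycle decomposes into cycles, two of which are different and meet. So its weight is at most $\frac14$.
\end{itemize}

\subsection{Cycles which connect components}

The {\it components} of a set of cycles are the classes of the equivalence relation generated by meeting. Let $S(\cC)=\lambda^v$, where $v$ is the number of vertices lying on members of $\cC$. Both $Q$ and $S$ are multiplicative over components. For a connected set $\cK$ with $Q(\cK)>0$ we define
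$$R(\cK)=\min_{\cA\subsetneq\cK}\frac{S(\cA)\,Q(\cA)}{Q(\cK)},\qquad L(\cK)=\min\{R(\cK),S(\cK)\},$$
where $\cA=\emptyset$ is allowed. A single cycle of weight $w$ has $R=1/(1-w)$ and $S=1/w$.

\begin{lem}\label{lem_connect}
Let $\cC$ be a set of at most four cycles, with components $\cK_1,\dots,\cK_q$ and $q\ge2$. Write $R_j,S_j,L_j$ for the values of $R,S,L$ on $\cK_j$. Then
\begin{enumerate}
\item $P\ge R_1\prod_{j\ge2}L_j$, and
\item $P\ge\min\{R_1R_2,\ R_1S_2+R_2S_1\}\prod_{j\ge3}L_j$.
\end{enumerate}
\end{lem}

\begin{proof}
For a cycle $u\notin\cC$ put $\xi(u)=w(u)Q(\cC^u)/Q(\cC)$. By (\ref{eq_rec}), $\xi(u)\le1$. Since $u$ avoids the vertices of $\cC^u$, we have $w(u)\ge S(\cC^u)/P$. Therefore
\begin{equation}\label{eq_xi}
P\,\xi(u)\ge\prod_{u\text{ meets }\cK_j}R_j\ \prod_{u\text{ misses }\cK_j}S_j .
\end{equation}
Because $\Gamma$ is strongly connected, there are cycles $u_1,u_2\notin\cC$ meeting $\cK_1$ and $\cK_2$ respectively. Taking $u=u_1$ proves (1). It also proves (2) if some cycle meets both $\cK_1$ and $\cK_2$. Assume that no cycle does so.

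If $u_1$ meets $u_2$, then $0\le Q(\cC\cup\{u_1,u_2\})=Q(\cC)\big(1-\xi(u_1)-\xi(u_2)\big)$. Adding the two instances of (\ref{eq_xi}) gives (2).

If $u_1$ and $u_2$ are disjoint, then $w(u_1)w(u_2)\ge S(\cC^{u_1}\cap\cC^{u_2})/P$. Hence
$$P\ge P\,\xi(u_1)\xi(u_2)\ge\prod_j\frac{S(\cA_j\cap\cA_j')\,Q(\cA_j)\,Q(\cA_j')}{Q(\cK_j)^2},$$
where $\cA_j=\cK_j^{u_1}$ and $\cA_j'=\cK_j^{u_2}$. The factors with $j=1,2$ are at least $R_1$ and $R_2$. For $j\ge3$ the set $\cK_j$ has at most two members, and one checks directly that $Q(\cA_j)Q(\cA_j')\ge Q(\cA_j\cap\cA_j')Q(\cK_j)$. So these factors are at least $L_j$, and (2) follows.
\end{proof}

\begin{lem}\label{lem_two}
If two different prime walks have weights $\alpha,\beta$ with $\alpha\beta>\mu^{-2}$, then $P>K\alpha\beta$.
\end{lem}

\begin{proof}
Put $\sigma=\sqrt{\alpha\beta}>1/\mu$. Both weights exceed $\frac14$ and their sum exceeds $1$, so the walks are disjoint cycles. Since $(1-\alpha)(1-\beta)\le(1-\sigma)^2$, Lemma~\ref{lem_connect}(2) and the inequality of the means give
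$$P\ge\min\Big\{\frac1{(1-\sigma)^2},\ \frac2{\sigma(1-\sigma)}\Big\}.$$
The first term exceeds $K\sigma^2$ because $\sigma(1-\sigma)<\mu^{-3}$ for $\sigma>1/\mu$. The second does because $K\sigma^3(1-\sigma)\le\frac{27}{256}K<2$.
\end{proof}

\subsection{Graphs with a double eigenvalue $1$}

\begin{prop}\label{prop_double}
Suppose that $\theta(t)=\det(I-tA)$ is reciprocal of degree $N$ and is divisible by $(1-t)^2$. Let $a$ be a shortest cycle, and let $\alpha=w(a)$. Then $P>K\alpha$.
\end{prop}

We assume for the rest of this section that the hypotheses hold and that $P\le K\alpha$, and derive a contradiction. Set
$$\omega=(K\alpha)^{-1/2},\qquad T=K\alpha(1-\alpha),\qquad\rho=(1-\sqrt\omega)^{-2}.$$
Call a prime walk {\it short} if its length is at most $N/2$. The weight of a short prime walk lies between $\omega$ and $\alpha$. We have $\omega\ge\mu^{-3}>0.236$, and hence $\rho>3.78$. Moreover
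\begin{equation}\label{eq_T}
T<\rho,\qquad T\le\tfrac14K<4.49,\qquad\alpha T\le\tfrac4{27}K<2.66 .
\end{equation}
To see the first inequality, note that $T<3.77$ if $\alpha\ge0.7$, while $\omega>0.282$ and $\rho>4.5$ if $\alpha\le0.7$.

\begin{lem}\label{lem_R}
If $\cK$ is a connected set of short cycles with $Q(\cK)>0$, then $R(\cK)\ge\min\{1/Q(\cK),\rho\}$.
\end{lem}

\begin{proof}
The choice $\cA=\emptyset$ gives $1/Q(\cK)$. For any other $\cA\subsetneq\cK$, take $u\in\cA$ and $v\in\cK\setminus\cA$ which meet, and put $x=w(u)$. Then $S(\cA)\ge1/x$ and $Q(\cA)\le(1-x)Q(\cA^v)$. By (\ref{eq_rec}),
$$\frac{Q(\cK)}{S(\cA)Q(\cA)}\le x\Big(1-\frac\omega{1-x}\Big)=1+\omega-(1-x)-\frac\omega{1-x}\le(1-\sqrt\omega)^2 .\qedhere$$
\end{proof}

\begin{lem}\label{lem_four}
We have $\alpha>0.56$, and $\Gamma$ has at least four short cycles.
\end{lem}

\begin{proof}
Write $\theta=\sum\theta_kt^k$. Counted with multiplicity, $\theta$ has at least four positive roots, namely $\lambda^{\pm1}$, $1$ and $1$. If $\theta_k\le0$ for all $0<k\le N/2$, then reciprocity allows at most three sign changes, contrary to Descartes' rule. So one of these coefficients is positive, and there are two disjoint cycles of total length at most $N/2$. Thus $\alpha^2\ge\omega$, which gives $\alpha\ge K^{-1/5}>0.56$. In particular $a$ is short.

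Let $h=\log\lambda$. Define $f(z)=0$ for $z\le0$. For $z>0$, put $f(z)=\cosh hz-1$ if $\theta$ is palindromic, and $f(z)=\sinh hz-hz$ if it is not. Pair the coefficients $\theta_k$ and $\theta_{N-k}$. The equation $\theta(1/\lambda)=0$, together with $\theta(1)=0$ in the first case and $\theta'(1)=0$ in the second, then gives
\begin{equation}\label{eq_f}
\sum_k\theta_k\,f(N/2-k)=0 .
\end{equation}
Suppose that there are only $r\le3$ short prime walks, of lengths $\ell_1,\dots,\ell_r$. By (\ref{eq_euler}), $\theta$ agrees with $\prod_i(1-t^{\ell_i})$ in degrees up to $N/2$. So the sum (\ref{eq_f}) equals $\nabla_{\ell_1}\cdots\nabla_{\ell_r}f(N/2)$, where $\nabla_\ell f(z)=f(z)-f(z-\ell)$. This is the integral of
$$\nabla_{\ell_r}f^{(r-1)}(N/2-t_1-\dots-t_{r-1})$$
over the box $0\le t_i\le\ell_i$. The functions $f,f',f''$ are nondecreasing, and strictly increasing for $z>0$. Hence the integral is positive, a contradiction. There are therefore at least four short prime walks.

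Suppose that one of them is not a cycle. Then $\omega\le\frac14$, so $\alpha\ge16/K>0.89$. The walk contains two cycles which meet and whose weights have product at least $\omega$. Call this pair $\cK_2$. Since $\alpha+\omega>1$, the cycle $a$ meets no other short cycle, so $\cK_1=\{a\}$ and $\cK_2$ are separate components. We have $R_1>9$ and $S_2\ge2$. Also $Q(\cK_2)\le1-2\sqrt\omega<\frac12$, so $R_2\ge2$ by Lemma~\ref{lem_R}. Now Lemma~\ref{lem_connect}(1) gives $P>18>K$, a contradiction.
\end{proof}

Fix three short cycles $b,c,d$ other than $a$, with weights $\beta,\gamma,\eta\in[\omega,\alpha]$. By Lemma~\ref{lem_four}, $\omega<0.32$.

\begin{lem}\label{lem_isolated}
The cycle $a$ is disjoint from $b$, $c$ and $d$.
\end{lem}

\begin{proof}
Suppose first that $a$ belongs to a connected set of three of our cycles. After renaming, either $b$ meets both $a$ and $c$, or $a$ meets the two disjoint cycles $b$ and $c$. The inequality $Q(\{a,b,c\})\ge0$ gives $\alpha\le1-\beta/(1-\gamma)$ in the first case, and $\alpha\le(1-\omega)^2$ in the second. Since $\omega<0.32$, both imply
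$$\alpha+\frac\omega{1-\omega}\le1 .$$
But the left side is an increasing function of $\alpha\ge0.56$, and its value at $0.56$ exceeds $1.02$.

So if the lemma fails, we may assume that $\cK_1=\{a,b\}$ is a component of $\{a,b,c,d\}$. From $\alpha+\omega\le1$ we get $\alpha<0.73$ and $\omega>0.276$. As $\beta<\frac12<\alpha$, the minimum defining $R_1$ is attained at $\cA=\{a\}$. Using $1/(1-\alpha)\ge4\alpha$, we find
$$\frac\alpha{R_1}=\alpha^2\Big(1-\frac\beta{1-\alpha}\Big)\le\alpha^2\big(1-4\mu^{-3}\sqrt\alpha\big)\le\frac15\Big(\frac{\mu^3}5\Big)^4<\frac1{9.7}.$$
If $c$ and $d$ are disjoint, each has $L\ge\min\{1/\alpha,1/(1-\omega)\}>1.369$. If they meet, the pair has $L\ge2$ by Lemma~\ref{lem_R}. In either case Lemma~\ref{lem_connect}(1) gives $P>9.7\times1.87\,\alpha>K\alpha$, a contradiction.
\end{proof}

Let $Q_0=Q(\{b,c,d\})$. It is positive, since $a$ is omitted.

\begin{lem}\label{lem_series}
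We have $1/Q_0>T$.
\end{lem}

\begin{proof}
We use the inequality $x^r(1-x)\le M_r:=r^r/(r+1)^{r+1}$, valid for $x,r>0$. We also use that pairwise disjoint cycles have total length at most $N$, so the product of their weights is at least $1/(K\alpha)$.

Suppose that $b,c,d$ are pairwise disjoint. Then $\beta\gamma\eta\ge1/(K\alpha^2)$, so $Q_0\le M_{2/3}^3(K\alpha^2)^{2/3}$ and
$$TQ_0\le K^{5/3}M_{2/3}^3M_{7/3}<0.56 .$$

Suppose that $\{b,c,d\}$ is connected. Then
$$Q_0\le1-3\omega+\omega^2\le1-2.68\,\omega\le M_4\,(2.68\,\omega)^{-4},$$
and so $TQ_0\le2.68^{-4}K^3M_3M_4<0.97$.

In the remaining case we may assume that $b$ meets $c$, that $\beta\ge\gamma$, and that $d$ is disjoint from both. Then $\gamma\eta\ge1/(K\alpha^2)$ and $\gamma\ge\omega$. Hence
\begin{align*}
Q_0\le(1-2\gamma)(1-\eta)&\le2^{-4/3}M_{4/3}M_{2/3}\,(\gamma\eta)^{-2/3}\gamma^{-2/3}\\
&\le2^{-4/3}M_{4/3}M_{2/3}\,K\alpha^{5/3}.
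\end{align*}
We have $M_{2/3}<0.3258$, $M_{4/3}<0.2033$, $M_{8/3}<0.1167$, $2^{-4/3}<0.3969$ and $K^2<322$. Therefore
$$TQ_0\le2^{-4/3}K^2M_{2/3}M_{4/3}M_{8/3}<0.99 .\qedhere$$
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_double}]
We apply Lemma~\ref{lem_connect}(2) to $\{a,b,c,d\}$, with $\cK_1=\{a\}$ and with $\cK_2$ chosen below. Write $\Pi=\prod_{j\ge3}L_j$. Multiplying by $1-\alpha$, we get
$$T\ge(1-\alpha)P\ge\min\Big\{R_2\Pi,\ \ S_2\Pi+\frac{1-\alpha}\alpha R_2\Pi\Big\}.$$
We will reach a contradiction by proving that
\begin{equation}\label{eq_goal}
\text{(i)}\ \ R_2\Pi>T,\qquad\qquad\text{(ii)}\ \ S_2\Pi+\frac{1-\alpha}\alpha R_2\Pi>T .
\end{equation}
Given (i), inequality (ii) follows if $S_2\Pi\ge K(1-\alpha)(2\alpha-1)$. By maximizing over $\alpha$, we see that this holds whenever
\begin{equation}\label{eq_suff}
S_2\Pi\ge2.25\qquad\text{or}\qquad S_2\Pi\ge1.73/\alpha .
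\end{equation}
Below we use (\ref{eq_T}) and Lemmas~\ref{lem_R} and \ref{lem_series} without further mention.

\medskip\noindent
{\it Case 1: $\{b,c,d\}$ is connected.} Let $\cK_2=\{b,c,d\}$. Then $R_2\ge\min\{1/Q_0,\rho\}>T$. If $x$ is the least of the three weights, then $0<Q_0\le1-3x+x^2$. So $S_2\ge1/x>\mu^2$, and (\ref{eq_suff}) holds.

\medskip\noindent
{\it Case 2: $b$ meets $c$, and $d$ is disjoint from both.} We may assume that $\gamma\le\beta$. Then $\gamma\le\frac12$ and $S(\{b,c\})\ge1/\gamma\ge2$.
\begin{itemize}
\item If $\eta\le\frac12$, let $\cK_2=\{b,c\}$, so that $\Pi=1/(1-\eta)$. Then $R_2\Pi\ge\min\{1/Q_0,\rho\}>T$, and $S_2\Pi\ge2/(1-\omega)>2.25$.
\item If $\eta>\frac12$ and $\gamma\ge\frac13$, let $\cK_2=\{b,c\}$ again. Now $\Pi=1/\eta\ge1/\alpha$ and $R_2\ge3$. So $R_2\Pi\ge3/\alpha>T$, and $S_2\Pi\ge2/\alpha$.
\item If $\eta>\frac12$ and $\gamma<\frac13$, let $\cK_2=\{d\}$. Now $\Pi\ge\min\{1/(1-\beta-\gamma),3\}>1.89$. So $R_2\Pi\ge\min\{1/Q_0,6\}>T$, and $S_2\Pi\ge1.89/\alpha$.
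\end{itemize}
In each subcase (i) and (\ref{eq_suff}) hold.

\medskip\noindent
{\it Case 3: $b,c,d$ are pairwise disjoint.} We may assume that $\beta\ge\gamma\ge\eta$. Let $\cK_2=\{b\}$. If $\gamma\le\frac12$, then $R_2\Pi=1/Q_0>T$. If $\gamma>\frac12$, then
$$R_2\Pi\ge\frac{L(\{d\})}{\beta(1-\beta)}\ge4\min\Big\{\frac1\alpha,\frac1{1-\omega}\Big\}>T .$$
This proves (i). By the inequality of the means, (ii) holds if
$$\frac{\Pi}{\sqrt{\beta(1-\beta)}}>\frac K2\sqrt{\alpha^3(1-\alpha)} .$$
The right side is less than $2.92$. If $\gamma\le\frac12$, the left side is at least $2/(1-\omega)^2>3.4$. If $\gamma>\frac12$, it is at least $(\beta^3(1-\beta))^{-1/2}>3.07$.

\medskip
Thus (\ref{eq_goal}) holds in all cases, and the proposition is proved.
\end{proof}

\section{Proofs of main results}\label{section_proof}

Let $\Phi$ be a pseudo-Anosov on $\varSigma=\varSigma_{g,n}$ with $n\ge1$. Let $\lambda$ be its dilatation, and put $m=|\chi(\varSigma)|$.

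If $m=1$, then $\varSigma=\varSigma_{1,1}$, because $\varSigma_{0,3}$ carries no pseudo-Anosov. In this case $\lambda+\lambda^{-1}=|\mathrm{tr}\,\Phi_*|\ge3$, and Theorem~\ref{thm_main} follows. It remains to prove that
\begin{equation}\label{eq_strict}
\lambda^m>\mu^2\qquad\text{whenever } m\ge2 .
\end{equation}

\subsection{The fully punctured case}

Suppose that $\Phi$ has no interior singularities. If there are two or more orbits of punctures, then (\ref{eq_strict}) follows from Theorem~\ref{thm_HT}(1). Otherwise we find a second orbit to remove.

\begin{lem}\label{lem_period}
Suppose that $\Phi$ is fully punctured, has one orbit of punctures, and $m\ge2$. Then $\Phi$ has an interior periodic point of period at most $m$.
\end{lem}

\begin{proof}
There are $2m$ prongs at the punctures, and they all have the same period $\ell$. Assume that there is no such periodic point. The Lefschetz formula shows that, for $1\le j\le m$, the trace of $\Phi_*^j$ on $H_1(\varSigma)$ is $1$ plus the number of prongs fixed by $\Phi^j$. Hence
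$$\det(I-t\Phi_*)\equiv(1-t)(1-t^\ell)^{2m/\ell}\pmod{t^{m+1}} .$$
The left side is reciprocal of degree $m+1$, so the coefficients of $t$ and $t^m$ have the same absolute value.

If $\ell=1$, these absolute values are $2m+1$ and $\binom{2m+1}m$, which differ for $m\ge2$. If $\ell\ge2$, the coefficient of $t$ is $-1$. The coefficient of $t^m$ is $\pm\binom{2m/\ell}{m/\ell}$ when $\ell$ divides $m$, is $\pm\binom m{(m-1)/2}$ when $\ell=2$ and $m$ is odd, and is $0$ otherwise. None of these numbers is $\pm1$.
\end{proof}

Remove an orbit of period $p\le m$ given by the lemma. Theorem~\ref{thm_HT}(1) then gives $\lambda^{2m}\ge\lambda^{m+p}>\mu^4$, which is (\ref{eq_strict}).

\subsection{Proof of Theorem~\ref{thm_main}}

Suppose now that $\Phi$ has $s\ge1$ interior singularities and that $m\ge2$. Assume, for a contradiction, that $\lambda^m\le\mu^2$. Remove the interior singularities, and put
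$$N=m+s,\qquad P=\lambda^N,\qquad h=\log\lambda .$$
Theorem~\ref{thm_HT}(1) gives $\lambda^N>\mu^4\ge\lambda^{2m}$. Hence
\begin{equation}\label{eq_s}
s\ge m+1 .
\end{equation}

Let $D$ be the total number of prongs at the original punctures of $\varSigma$. Let $k(z)\ge3$ be the number of prongs at an interior singularity $z$. The Euler-Poincar\'e formula reads
\begin{equation}\label{eq_EP}
2m=D+\sum_z(k(z)-2).
\end{equation}
By (\ref{eq_s}), some $z$ has $k(z)=3$. Moreover the integer
$$E:=D+\sum_z(k(z)-3)=3m-N$$
is less than $m$. Therefore
\begin{equation}\label{eq_E}
P\le K\lambda^{-E}\qquad\text{and}\qquad\lambda^{-E}>\mu^{-2}.
\end{equation}

Let $X_O$ be the set of $3$-pronged interior singularities. Let $X_I$ consist of the other interior singularities and the original punctures. We use the graph $\Gamma$, the polynomials $\theta,\theta_+,\zeta$ and the set $J$ of Section~\ref{section_track}.

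\begin{lem}\label{lem_structure}
The prongs at the original punctures form a single prong cycle, of length $D$. Each orbit in $J$ consists of $4$-pronged interior singularities.
\end{lem}

\begin{proof}
By Lemmas~\ref{lem_prong} and \ref{lem_two} and by (\ref{eq_E}), no two prong cycles have total length at most $E$. Since $D\le E$, the first claim follows. In particular the original punctures form one orbit. By Lemma~\ref{lem_theta}(2), this orbit is not in $J$.

Suppose that an orbit $i\in J$ has $k\ge6$ prongs at each point. By Lemma~\ref{lem_theta}(2), it has a prong cycle of length at most $kp_i/2\le(k-3)p_i$. This cycle and the one of length $D$ have total length at most $E$, a contradiction.
\end{proof}

\begin{lem}\label{lem_nonzero}
We have $\theta_+(1)\ne0$.
\end{lem}

\begin{proof}
Otherwise $(1-t)^2$ divides the palindromic polynomial $\theta_+$, and hence divides $\theta$. The polynomial $\theta$ is reciprocal of degree $N$, since $\det A=\pm1$ by the proof of Lemma~\ref{lem_theta}. The graph $\Gamma$ has a prime walk of length $D$, so a shortest cycle has weight $\alpha\ge\lambda^{-D}\ge\lambda^{-E}$. Proposition~\ref{prop_double} now contradicts (\ref{eq_E}).
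\end{proof}

Put $x=hD$, and put $y_i=hp_i$ for $i\in J$. By (\ref{eq_E}) we have $x<\log\mu^2$. By Lemma~\ref{lem_structure} we have $E\ge D+\sum_{i\in J}p_i$, and so
\begin{equation}\label{eq_deg}
h\deg\theta_+=hN-\sum_{i\in J}y_i\le\log K-x-2\sum_{i\in J}y_i .
\end{equation}

\begin{lem}\label{lem_unit}
We have $\theta_+(1)=\pm1$.
\end{lem}

\begin{proof}
We apply Lemma~\ref{lem_max} to $\theta_+$, whose roots satisfy $\lambda^{-1}\le|t|\le\lambda$. By (\ref{eq_euler}), the sum in that lemma is
$$\sum_u\kappa(h|u|)-\sum_{i\in J}\kappa(y_i).$$
We keep only the prime walks coming from prong cycles. The original punctures contribute $\kappa(x)$. An orbit $i\in J$ has two prong cycles of length $2p_i$ or four of length $p_i$, so it contributes at least $2\kappa(2y_i)$. With (\ref{eq_deg}) and Lemma~\ref{lem_kappa}, this gives
\begin{align*}
\log|\theta_+(1)|&\le\tfrac12\log K-\Psi(x)-\sum_{i\in J}\big(2\kappa(2y_i)-\kappa(y_i)+y_i\big)\\
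&\le\tfrac12\log K-\Psi(x)<1.444-0.758<\log2 .
\end{align*}
By Lemma~\ref{lem_nonzero}, $\theta_+(1)$ is a nonzero integer. The claim follows.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm_main}]
By Lemma~\ref{lem_zeta},
$$\zeta_+(t):=\frac{\zeta(t)}{\prod_{i\in J}(1-t^{p_i})}=\frac{\Delta(t)}{(1-t)^2}\prod_{i\notin J}(1-t^{p_i}).$$
At least two orbits lie outside $J$: the original punctures, and an orbit in $X_O$. So $\zeta_+$ is a reciprocal polynomial with integer coefficients, of the same degree as $\theta_+$. Since $A\equiv B\pmod2$, we have $\zeta_+\equiv\theta_+\pmod2$. Thus $\zeta_+(1)$ is odd by Lemma~\ref{lem_unit}.

In particular $\zeta_+(1)\ne0$, so exactly two orbits lie outside $J$. Hence $X_O$ is a single orbit, say of size $q$, and all other interior singularities lie in orbits of $J$. Moreover
$$|\zeta_+(1)|=|\Delta(1)|\,nq\ge q .$$

We now apply Lemma~\ref{lem_max} to the product $\theta_+\zeta_+$. A prime walk $u$ contributes $2\kappa(h|u|)$ if $\varepsilon(u)=+1$, and $\kappa(2h|u|)>0$ if $\varepsilon(u)=-1$. The walks coming from prong cycles have sign $+1$ by Lemma~\ref{lem_prong}. So the estimate in the proof of Lemma~\ref{lem_unit} is doubled, and we get
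\begin{equation}\label{eq_q}
\log q\le\log K-2\Psi(x).
\end{equation}
The right side is less than $2.888-1.516<\log4$. Hence $q\le3$.

Let $p=\sum_{i\in J}p_i$. Then $s=q+p$, and (\ref{eq_EP}) becomes $2m=D+q+2p$. By (\ref{eq_s}) we have $q\ge D+2$. It follows that $q=3$ and $D=1$. Since $m\ge2$, we now have $x=h\le\log\mu$. By Lemma~\ref{lem_kappa}(1), the right side of (\ref{eq_q}) is less than $2.888-1.84<\log3$. This contradiction proves (\ref{eq_strict}) and the theorem.
\end{proof}

\subsection{Proofs of Corollaries~\ref{cor_manifold} and \ref{cor_dil}}

\begin{proof}[Proof of Corollary~\ref{cor_manifold}]
The fiber has a puncture, and $\Phi$ is pseudo-Anosov. There is one conjugacy class of trace $3$ in $\mathrm{SL}_2(\mathbb Z)$ and one of trace $-3$. Their mapping tori are $m004$ and $m003$. So (1) follows from Theorem~\ref{thm_main}.

For (2), suppose first that the fiber is non-orientable. Then $\Phi$ has an orientation-preserving lift to the orientation double cover, which has at least two punctures. Theorem~\ref{thm_main} gives $2\,\Ent(\Phi)>\log\mu^2$. If the fiber is orientable, we apply the theorem to $\Phi^2$ instead. Equality holds exactly when the fiber is $\varSigma_{1,1}$ and $\Phi_*$ has determinant $-1$ and trace $\pm1$. Up to conjugacy and inversion there is one such matrix, and its mapping torus is the Gieseking manifold.
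\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_dil}]
Part (1) restates the inequality of Theorem~\ref{thm_main}. For (2), remove the periodic orbit and apply the theorem on $\varSigma_{g,p}$.
\end{proof}

\section{Remarks}\label{section_remarks}

The original punctures enter the proof in two ways. Their prongs provide a prime walk of length at most $E$, which is used in Lemmas~\ref{lem_nonzero} and \ref{lem_unit}. They also ensure that there are two orbits of punctures after the singularities are removed, so that Theorem~\ref{thm_HT}(2) applies. Both fail for a pseudo-Anosov on a closed surface whose singularities form one orbit of $3$-pronged points. We nevertheless expect the same bound.

\begin{conj}\label{conj}
For every $g\ge2$ we have $\delta_{g,0}^{\,2g-2}>\mu^2$.
\end{conj}

Corollary~\ref{cor_dil}(2) proves the asymptotic form of this inequality for any sequence of pseudo-Anosovs having periodic points of period $o(g)$. The constant in Conjecture~\ref{conj} cannot be raised by much, since $\delta_{2,0}^{\,2}\approx2.97$ \cite{CH}.

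\end{document}
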